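\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Blow-up manifolds and rotational instability for CSS]{Blow-up manifolds and rotational instability for the equivariant self-dual Chern--Simons--Schr\"odinger equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

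\begin{abstract}
We study finite-time blow-up for the $m$-equivariant self-dual Chern--Simons--Schr\"odinger equation, for every $m\ge1$ and for arbitrary data in $H^1$. We prove that every finite-time blow-up is pseudoconformal, and that the data blowing up at nearby times form a $C^1$ manifold of codimension one. Solutions starting off this manifold survive the expected blow-up time: they concentrate to a scale comparable to their distance from the manifold, change phase by $\pm(m+1)\pi$, and expand. In the near-soliton regime they are moreover global and scatter. This proves the rotational instability conjecture of Kim and Kwon, and shows that generic finite energy solutions are global. Previously, the rate was known for $H^3$ data, and a Lipschitz blow-up manifold was known for $m\ge3$ and $H^5$ data close to the soliton.

The proof combines the conjugation identity with a scale-invariant local smoothing estimate. The scale and phase of the soliton define a point of the complex plane which moves almost freely, and blow-up occurs exactly when this point hits the origin.
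\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper describes all finite energy solutions of the equivariant self-dual Chern--Simons--Schr\"odinger equation that blow up in finite time, together with the solutions near them. Throughout, the equivariance index is an integer $m\ge1$.

\subsection{Self-dual Chern--Simons--Schr\"odinger equation}

The model is due to Jackiw and Pi \cite{JP}. In the Coulomb gauge, the radial part $u$ of an $m$-equivariant field $e^{im\theta}u(t,r)$ solves
\begin{equation}\label{CSS}\tag{CSS}
i\partial_tu+\Big(\partial_r^2+\frac1r\partial_r\Big)u-\frac{a[u]^2}{r^2}u-A_0[u]u+|u|^2u=0,
\end{equation}
where
\[
a[u]=m-\frac12\int_0^r|u|^2r'dr',\qquad A_0[u]=-\int_r^\infty a[u]|u|^2\frac{dr'}{r'}.
\]

\subsubsection*{Energy space}
We set
\[
\|f\|^2=\int_0^\infty|f|^2r\,dr,\qquad\|f\|_{\cH}^2=\|\partial_rf\|^2+\|f/r\|^2 .
\]
Then $\cH\subset L^\infty$, and the space of radial parts of $m$-equivariant $H^1$ functions is $H^1_m=L^2\cap\cH$. The nonlinearity is a sum of bounded cubic and quintic forms on $H^1_m$. Hence \eqref{CSS} has a smooth local flow on $H^1_m$. If the forward lifespan $T_+(u_0)$ is finite, then $\|u(t)\|_{\cH}\to\infty$ as $t\uparrow T_+$.

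\subsubsection*{Symmetries and self-duality}
The equation is invariant under phase rotation, time reversal, the scaling $u\mapsto\la^{-1}u(\la^{-2}t,\la^{-1}r)$, and the pseudoconformal transform. The charge $\|u\|^2$ is conserved. So is the energy, which is a constant multiple of $\|q\|^2$, where
\[
q=D_uu,\qquad D_u=\partial_r-\frac{a[u]}r .
\]

\subsubsection*{Static solution $Q$}
The nonzero functions in $H^1_m$ with $q=0$ are exactly the functions $Q_{\la,\gamma}=\la^{-1}e^{i\gamma}Q(\cdot/\la)$, where
\[
Q(r)=\sqrt8(m+1)\frac{r^m}{1+r^{2m+2}};
\]
see \cite{JP,KK,LL}. The pseudoconformal transform of $Q$ is the blow-up solution $S(t,r)=|t|^{-1}Q(r/|t|)e^{-ir^2/(4|t|)}$, $t<0$.

\subsection{Known results}

Liu and Smith \cite{LS} proved well-posedness in $L^2$ and scattering when $\|u\|<\|Q\|$. Li and Liu \cite{LL} classified the $H^1_m$ solutions with $\|u\|=\|Q\|$. In particular, those that blow up in finite time coincide with $S$ up to symmetries.

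Above the threshold, Kim and Kwon \cite{KK19} constructed pseudoconformal blow-up solutions with prescribed radiation. They also exhibited a special family of perturbations that rotate abruptly and do not blow up. In \cite{KK} they constructed pseudoconformal blow-up from $H^3_m$ data close to $Q$, under one scalar condition. For $m\ge3$ and $H^5_m$ data they proved that these data form a Lipschitz manifold of codimension one. They left the cases $m=1,2$ open, and conjectured that all data near the manifold but off it display the same rotation. This \emph{rotational instability conjecture} is restated in \cite[Section~1]{Kim}.

For arbitrary $H^1_m$ blow-up solutions, Kim, Kwon, and Oh \cite{KKO22} proved that $u(t)-Q_{\la(t),\gamma(t)}$ converges in $L^2$, with $\la(t)\ls T-t$. The exact rate and the convergence of the phase were left open. Kim \cite{Kim} then showed that $H^3_m$ blow-up solutions are pseudoconformal. When $m=0$ the picture is different: there is logarithmically corrected blow-up from smooth data \cite{KKO20}, and a continuum of rates in the energy space \cite{KKO24}.

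\subsection{Main results}

Our first theorem extends the rigidity of the blow-up rate to the energy space.

\begin{thm}[Rigidity]\label{thm:rigid}
Let $m\ge1$, and let $u$ be an $H^1_m$ solution with $T=T_+<\infty$. Then there are $\ell\in(0,\infty)$, $\gamma^*\in\R$, and $u^*\in H^1_m$ such that
\[
u(t)-Q_{\ell(T-t),\gamma^*}\to u^*\quad\text{in }L^2\text{ as }t\uparrow T.
\]
\end{thm}

The main theorem describes a full neighborhood of any such solution.

\begin{thm}[Blow-up manifold and rotational instability]\label{thm:main}
Let $m\ge1$, and let $\bar u_0\in H^1_m$ satisfy $\bar T=T_+(\bar u_0)<\infty$. There are times $0\le T_0<\bar T<T_1$ and an open neighborhood $\mathcal U$ of $\bar u_0$ in $H^1_m$ with the following properties.
\begin{itemize}
\item (Blow-up manifold) The set $\cM=\{u_0\in\mathcal U:T_+(u_0)\le T_1\}$ is a $C^1$ submanifold of codimension one. It is closed in $\mathcal U$, and $\mathcal U\setminus\cM$ has two components $\mathcal U_\pm$. On $\cM$, the function $T_+$ is $C^1$ and less than $T_1$.
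\item (Rotational instability) If $u_0\in\mathcal U_\pm$, then on $[T_0,T_1]$ we have $\|u(t)-Q_{\la(t),\gamma(t)}\|_{H^1_m}\ls1$, where
\begin{equation}\label{eq:rot}
\begin{aligned}
\la(t)&=\ell\sqrt{(t-t_c)^2+\eta^2}\,\big(1+O(\la(t)^{1/2})\big),\\
\gamma(t)&=\gamma_c+(m+1)\arctan\frac{t-t_c}{\eta}+O(\la(t)^{1/2}).
\end{aligned}
\end{equation}
The real numbers $\ell,\gamma_c,t_c,\eta$ depend on $u_0$. They satisfy $\ell\sim1$ and $\pm\eta\sim\operatorname{dist}(u_0,\cM)$, and $t_c\to T_+(u_*)$ as $u_0\to u_*\in\cM$.
\end{itemize}
The implicit constants depend only on $m$ and $\bar u_0$.
\end{thm}

\begin{cor}[Generic global existence]\label{cor:generic}
Let $m\ge1$. The data in $H^1_m$ that blow up in finite time, in either time direction, form a countable union of $C^1$ hypersurfaces. In particular they form a meagre set.
\end{cor}

Close to the soliton we can follow the solutions for all later times. Write $(f,g)_r=\Re\int_0^\infty f\bar g\,r\,dr$.

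\begin{thm}[Blow-up or scattering]\label{thm:near}
Let $m\ge1$. There is $\alpha>0$ such that the following holds for $0<b<\alpha$ and
\[
\mathcal S_b=\big\{u_0\in H^1_m:\ \|u_0-Q+ib\tfrac{r^2}4Q\|_{\cH}<\alpha b,\ \ \|u_0\|^2<\|Q\|^2+\alpha\big\}.
\]
\begin{itemize}
\item (Blow-up manifold) The set $\cM_b=\{u_0\in\mathcal S_b:T_+(u_0)<\infty\}$ is a $C^1$ hypersurface, closed in $\mathcal S_b$.
\item (Uniqueness) A $C^1$ curve in $\mathcal S_b$ whose velocity $v$ always satisfies $(v,Q)_r<-b^{1/4}\|v\|_{\cH}$ meets $\cM_b$ at most once.
\item (Rotation and scattering) If $u_0\in\mathcal S_b\setminus\cM_b$, then $u$ scatters forwards in $L^2$. The rescaled solution $b^{-1}u(b^{-2}t,b^{-1}r)$ has a decomposition obeying \eqref{eq:rot} on $[0,T_1]$, with $\ell\sim1$, $\eta\neq0$, and $t_c+|\eta|\ls b$. Here $T_1>0$ and the implicit constants depend only on $m$.
\end{itemize}
\end{thm}

\emph{Comments on the results.}

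1. \emph{Higher regularity of the data.} Locally $\cM$ is the zero set of a $C^1$ function on $H^1_m$ with nonzero differential. Since $H^s_m$ is dense in $H^1_m$, the set $\cM\cap H^s_m$ is a $C^1$ hypersurface of $H^s_m$ for every $s\ge1$.

2. \emph{Comparison with \cite{KK}.} Up to symmetries, the set $\cO_{init}$ of \cite{KK} consists of the data $P(\cdot;b,\eta_0)+\eps_0$ with $b<b^*$, $|\eta_0|\ls b^{3/2}$, and $\|\eps_0\|_{H^3_m}<b^3$. The bounds in \cite[Lemma~3.2 and Proposition~3.3]{KK} give
\[
\|P-Q+ib\tfrac{r^2}4Q\|_{\cH}+\big|\|P\|^2-\|Q\|^2\big|\ls b^{3/2},\quad\|\partial_\eta P\|_{\cH}\ls1,\quad-(\partial_\eta P,Q)_r\gtrsim1 .
\]
So for small $b^*$, Theorem~\ref{thm:near} applies to the curves parametrized by $\eta_0$. The value of $\eta_0$ produced by \cite[Theorem~1.1]{KK} is therefore the only one that leads to blow-up, and all other values lead to rotation and scattering. Thus the uniqueness and manifold assertions of \cite[Theorem~1.3]{KK} hold for all $m\ge1$, in $H^3_m$, and with $C^1$ regularity.

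3. \emph{Range of $m$.} Theorem~\ref{thm:rigid} fails for $m=0$ by \cite{KKO24}. For $m<0$ there is no finite-time blow-up in the energy space \cite{KKO22}.

4. \emph{What is not proved.} For large data, Theorem~\ref{thm:main} controls the solution only up to $T_1$. We do not exclude a second collapse at a later time, although by Corollary~\ref{cor:generic} this can happen only for a meagre set of data.

\subsection{Strategy of the proof}\ 

1. \emph{Complex modulation parameters.} We combine scale and phase into $\zeta=\la e^{i\gamma/(m+1)}$. We use no modified profile. Instead we project $q$ on the zero mode of its own linear equation, and this defines a second parameter $\nu\in\C$. In these variables the formal ODE system of \cite{KK19,KK} becomes $\zeta_t=\nu$, $\nu_t=0$. If the resulting line misses the origin, then $\arg\zeta$ changes by $\pm\pi$.

2. \emph{Local smoothing.} The rest of $q$ is encoded in a function $w$, which solves a Schr\"odinger equation with a repulsive potential. The conjugation identity behind this is from \cite{KK}, and its nonlinear form was exploited in \cite{KKO20,Kim}. Monotonicity from repulsivity goes back to \cite{RS} and is used in \cite{KK,Kim}. Local energy decay for this family of operators is a basic tool for Schr\"odinger maps \cite{GKT,BT,BPT}. We prove the version that we need with Morawetz multipliers adapted to the frequency, an idea also found in \cite{BPT}.

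3. \emph{Rigidity.} With $g$ a local norm of $w$, we obtain
\[
|\zeta_t-\nu|\ls\la g,\qquad|\nu_t|\ls|\nu|g+\la g^2 .
\]
Local smoothing bounds $\int g^2dt$ as long as $\zeta$ changes only by a small fraction of itself. The errors vanish with $(\zeta,\nu)$, and this prevents $\zeta$ from reaching the origin with zero velocity.

4. \emph{Difference estimates.} In \cite{KK}, solutions are compared at equal scales, which costs two derivatives. We compare them at equal times. The derivative of $w$ with respect to the data may then grow like $\la^{-1}$, but the derivative of $\zeta$ converges. This is enough to differentiate the complex time at which the line traced by $\zeta$ vanishes. The manifold is the set where this time is real.

\subsection*{Notation}
We put $k=m+1$, $\Delta=\partial_r^2+r^{-1}\partial_r$, $\langle f,g\rangle=\int_0^\infty f\bar g\,r\,dr$, and $|f|_{-1}=|\partial_rf|+|f|/r$. The smooth cutoff $\chi_R=\chi(\cdot/R)$ equals $1$ on $[0,R]$ and vanishes on $[2R,\infty)$. For $\zeta=\la e^{i\theta}\ne0$ we write $f_\zeta=\la^{-1}e^{ik\theta}f(\cdot/\la)$, so that $Q_\zeta=Q_{\la,k\theta}$. The real differential of $\zeta\mapsto f_\zeta$ in the direction $z\in\C$ is $\partial f_\zeta[z]$. Constants may always depend on $m$.

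\subsection*{Organization of the paper}
Section~\ref{sec:lin} contains the linear theory, and Section~\ref{sec:mod} the modulation estimates. Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:rigid}, and the other results in Section~\ref{sec:manifold}. Appendix~\ref{app} contains the compactness and coercivity lemmas.

\section{Conjugation identities and local smoothing}\label{sec:lin}

\subsection{Linearization of (CSS)}
Let $B_fg=r^{-1}\int_0^r\Re(\bar fg)r'dr'$. The differential of $u\mapsto D_uu$ is $L_u=D_u+uB_u$, and \eqref{CSS} reads
\begin{equation}\label{eq:u}
i\partial_tu=L_u^*q=D_u^*q+Vu,\qquad V=\int_r^\infty\Re(\bar uq)\,dr' .
\end{equation}
Set $A_u=D_u-r^{-1}$, so that $A_u^*A_u=-\Delta+r^{-2}(1+a[u])^2-\frac12|u|^2$. The conjugation identity \cite[Proposition~2.2]{KK} is
\begin{equation}\label{eq:q}
i\partial_tq=A_u^*A_uq+Vq .
\end{equation}
For $H^1_m$ solutions it follows, in the sense of distributions, by applying $D_u$ to \eqref{eq:u} and using
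\begin{equation}\label{eq:flux}
\partial_ta[u]=r\Im(\bar uq),\qquad D_uD_u^*=A_u^*A_u+|u|^2 .
\end{equation}
The operator in \eqref{eq:q} is a bounded perturbation of $-\Delta+k^2r^{-2}$, which is essentially self-adjoint on $C_c^\infty(0,\infty)$. Hence \eqref{eq:q} holds in Duhamel form. All linear equations below are understood in that form. Identities for them are justified by approximating the data and the forcing terms by elements of the operator domain.

Put $\Phi=rQ$ and $h=1+a[Q]=k(1-r^{2k})/(1+r^{2k})$. Then
\begin{equation}\label{eq:alg}
rh'=h^2-k^2=-\tfrac12r^2Q^2,\qquad r\Phi'=h\Phi,\qquad\langle h\Phi,\Phi\rangle=-\|\Phi\|^2 .
\end{equation}
Here $\Phi\ls(1+r)^{-2}$ because $m\ge1$. These relations give $L_Q^*\Phi=2kQ$ and $L_Q^*(i\Phi)=-2ihQ$. Since $\partial Q_\zeta[z]=-(\Re z)hQ+ik(\Im z)Q$ at $\zeta=1$, we obtain
\begin{equation}\label{eq:null}
-iL_Q^*(c\Phi)=\partial Q_\zeta[-2ic]\big|_{\zeta=1},\qquad c\in\C .
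\end{equation}

For $\la>0$ let $h_\la=h(\cdot/\la)$ and $A_\la=\partial_r-h_\la/r$. Then $A_\la\Phi_\la=0$ and
\[
H_\la:=A_\la A_\la^*=-\Delta+\frac{k^2+1+2h_\la}{r^2}.
\]
The numerator is decreasing in $r$ and at least $m^2\ge1$. Thus $H_\la$ is essentially self-adjoint on $C_c^\infty(0,\infty)$, and $\|A_\la^*w\|\sim\|w\|_{\cH}$. The group $e^{-itH_\la}$ extends to $\cH$ and preserves $\|A_\la^*\cdot\|$. The range of $A_\la^*:\cH\to L^2$ is closed, with orthogonal complement $\C\Phi_\la$. Therefore
\[
\C\times\cH\ni(c,w)\mapsto c\Phi_\la+A_\la^*w\in L^2
\]
is an isomorphism, and it depends smoothly on $\la$. We write $J_\la:L^2\to\cH$ for the second component of its inverse.

\subsection{Adapted norms}
Define
\[
\|w\|_\la=\|(\la+r)^{-1}A_\la^*w\|,\qquad\|G\|_{\la,*}=\la\big\|(1+r/\la)^{5/2}|G|_{-1}\big\| .
\]
The formula $w=-(r\Phi)^{-1}\int_0^r\Phi\,(A_1^*w)\,r'dr'$ gives $|w|\ls(1+r)^{m+1/2}\|w\|_1$. Also $\partial_\la A_\la^*=-rQ_\la^2/(2\la)$, $\partial_\la H_\la=Q_\la^2/\la$, and $Q^2\ls r^{2m}(1+r)^{-4m-4}$. By scaling it follows that
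\begin{equation}\label{eq:dl}
\|(\la+r)(\partial_\la A_\la^*)w\|\ls\la\|w\|_\la,\qquad\|(\partial_\la H_\la)w\|_{\la,*}\ls\la^{-1}\|w\|_\la .
\end{equation}
The same pointwise bound shows that $\|w\|_\la\sim\|w\|_{\la'}$ when $\la\sim\la'$.

\subsection{Local smoothing}

\begin{prop}[Local smoothing]\label{prop:LS}
There is $\kappa_0>0$ with the following property. Let $I=[t_0,t_1]$, and let $\la\in C(I)$ satisfy $|\la(t)/\la(t_0)-1|\le\kappa_0$. If $w\in C(I;\cH)$ solves $i\partial_tw-H_{\la(t)}w=F+G$, then
\[
\sup_I\|w\|_{\cH}+\big\|\|w\|_\la\big\|_{L^2(I)}\ls\|w(t_0)\|_{\cH}+\int_I\|F\|_{\cH}\,dt+\big\|\|G\|_{\la,*}\big\|_{L^2(I)} .
\]
\end{prop}

\begin{proof}
By scaling let $\la(t_0)=1$, and write $A=A_1$, $H=H_1$. By \eqref{eq:dl} we have $\|(H_{\la(t)}-H)w\|_{1,*}\ls\kappa_0\|w\|_1$. This term can be added to $G$ and absorbed, so we may assume $\la\equiv1$.

\textbf{Step 1.} A Morawetz inequality.

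Let $w\in C(I;H^1_m)$ solve $i\partial_tw-Hw=G$. Then $\psi=r^{1/2}w$ solves a one-dimensional Schr\"odinger equation with potential $W=(k^2+\frac34+2h)r^{-2}$, and $-W'\ge\frac32r^{-3}$. For $R\ge1$ let $\varphi=r/(R+r)$ and $\mathcal P=\Im\int\varphi\bar\psi\psi'dr$. Then $|\mathcal P|\ls\|w\|\|w\|_{\cH}$ and
\[
\frac{d\mathcal P}{dt}=\int\Big(2\varphi'|\psi'|^2-\big(\varphi W'+\tfrac12\varphi'''\big)|\psi|^2\Big)dr+O\Big(\int|G||w|_{-1}r\,dr\Big).
\]
Since $Rr^2\le\frac4{27}(R+r)^3$,
\[
-\varphi W'-\tfrac12\varphi'''\ge\frac3{2r^2(R+r)}-\frac{3R}{(R+r)^4}\ge\frac1{r^2(R+r)} .
\]
Put $\mathfrak m_R(w)^2=R\|(R+r)^{-1}|w|_{-1}\|^2+\|(R+r)^{-1/2}w/r\|^2$. We have shown that
\begin{equation}\label{eq:mor}
\int_I\mathfrak m_R(w)^2dt\ls\sup_I\|w\|\|w\|_{\cH}+\int_I\!\int|G||w|_{-1}r\,dr\,dt .
\end{equation}

\textbf{Step 2.} The contribution of $G$.

Suppose that $w(t_0)=0$ and $F=0$. Each of $|\langle G,w\rangle|$, $|\langle A^*G,A^*w\rangle|$, and $\int|G||w|_{-1}r\,dr$ is $O(\|G\|_{1,*}\mathfrak m_1(w))$. The identities for $\|w\|^2$ and $\|A^*w\|^2$, together with \eqref{eq:mor}, give
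\[
\sup_I\|w\|_{H^1_m}^2+\int_I\mathfrak m_1(w)^2dt\ls\int_I\|G\|_{1,*}\mathfrak m_1(w)\,dt .
\]
As $\|w\|_1\ls\mathfrak m_1(w)$, the desired bound follows from Cauchy--Schwarz.

\textbf{Step 3.} An elliptic inequality.

For $w$ in the domain of $H$ and $R\ge1$, we claim that
\begin{equation}\label{eq:ell}
\|w\|_1\ls R\|r^{-1}Hw\|_{L^2(r<2R)}+\|(R+r)^{-1}|w|_{-1}\| .
\end{equation}
Only the region $r<2R$ needs an argument. The function $p=A^*w$ solves $Ap=Hw$. Hence $p=c\Phi+\tilde p$ with $c\in\C$ and $\tilde p=\Phi\int_1^r\Phi^{-1}Hw\,dr'$. With respect to $dr'/r'$, the kernel of $Hw\mapsto\tilde p/r$ is $O(\min\{r/r',r'/r\})$, because $k\ge2$. Schur's test gives
\[
\|r^{-2}\tilde p\|_{L^2(r<2R)}\ls\|r^{-1}Hw\|_{L^2(r<2R)} .
\]
This bounds the contribution of $\tilde p$ to \eqref{eq:ell}. It also bounds $\langle\tilde p,\chi_R\Phi\rangle$ by the right side of \eqref{eq:ell}, since $\|r^2\Phi\|_{L^2(r<2R)}\ls R$. Finally,
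\[
|\langle p,\chi_R\Phi\rangle|=|\langle w,\chi_R'\Phi\rangle|\ls R^{-2}\|w\|_{L^2(R<r<2R)},\qquad\langle\Phi,\chi_R\Phi\rangle\gtrsim1 .
\]
So $|c|$ is bounded by the right side of \eqref{eq:ell}, and the claim follows.

\textbf{Step 4.} The homogeneous estimate.

Let $w=e^{-itH}w(0)$. Let $w_0$ be its spectral projection to $H\ge1$, and for $n\ge1$ let $w_n$ be its projection to $4^{-n}\le H<4^{1-n}$. By density we may assume that only finitely many $w_n$ are nonzero.

Put $R=2^n$ and $e_n=\|A^*w_n\|$, so that $\|w_n\|\le Re_n$. By \eqref{eq:mor},
\[
\int_\R\|(R+r)^{-1}|w_n|_{-1}\|^2dt\ls e_n^2 .
\]
For $n\ge1$, the same bound applied to $Hw_n$ gives
\[
\int_\R R^2\|r^{-1}Hw_n\|_{L^2(r<2R)}^2dt\ls R^4\|A^*Hw_n\|^2\ls e_n^2 .
\]
Thus $\int_\R\|w_n\|_1^2dt\ls e_n^2$, directly if $n=0$ and by \eqref{eq:ell} if $n\ge1$. The functions $t\mapsto(1+r)^{-1}A^*w_n(t)$ have essentially disjoint Fourier supports in time, so they are orthogonal in $L^2(\R;L^2)$. Summing gives $\int_\R\|w\|_1^2dt\ls\|w(0)\|_{\cH}^2$.

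The contribution of $F$ now follows from Duhamel's formula and Minkowski's inequality.
\end{proof}

\section{Modulation estimates}\label{sec:mod}

\subsection{Decomposition of solutions}
Fix $M_0>0$; constants may now depend on it. By scaling we will always arrange that $\|q\|<1$. For a large $K_0$, let
\[
\cT=\{u\in H^1_m:\ \|u\|<M_0,\ \|D_uu\|<1,\ \|u\|_{\cH}>K_0\}.
\]
Fix $Z^1,Z^2\in C_c^\infty(0,\infty)$, with $Z^1$ real and $Z^2$ imaginary, such that $(hQ,Z^1)_r\ne0$ and $(iQ,Z^2)_r\ne0$.

\begin{lem}[Decomposition]\label{lem:dec}
If $K_0$ is large, every $u\in\cT$ can be written as
\begin{equation}\label{eq:dec}
u=Q_\zeta+\eps,\qquad\zeta=\la e^{i\theta},\qquad(\eps,Z^1_\zeta)_r=(\eps,Z^2_\zeta)_r=0,
\end{equation}
with $\la\|\eps\|_{\cH}$ small and $\la\sim\|u\|_{\cH}^{-1}$. The parameter $\zeta$ is unique up to $k$-th roots of unity and is locally a smooth function of $u$. Moreover,
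\begin{equation}\label{eq:coer}
\|\eps\|_{\cH}\ls\|q\|,\qquad\|(\la+r)^{-1}|\eps|_{-1}\|\ls\|(\la+r)^{-1}q\| .
\end{equation}
\end{lem}

\begin{proof}
Rescale so that $\|u\|_{\cH}=1$; then $\|q\|<1/K_0$. By Lemma~\ref{lem:comp}, $u$ is close in $\cH$ to some $Q_\zeta$. The matrix $z\mapsto((\partial Q_\zeta[z],Z^j_\zeta)_r)_{j=1,2}$ is invertible, so the implicit function theorem gives \eqref{eq:dec}. When $\zeta=1$ we have $q=D_u\eps+QB_{Q+\eps/2}\eps$, and \eqref{eq:coer} follows from Lemma~\ref{lem:coer}.
\end{proof}

Along a solution we choose $\zeta$ continuously. We define $c,\nu\in\C$ and $w\in\cH$ by
\[
q=c\Phi_\la+p,\qquad p=A_\la^*w,\qquad\nu=-2ie^{-im\theta}c .
\]
Multiplying $\zeta$ by a $k$-th root of unity multiplies $\nu$ by the same root. We put
\[
g=1+\|w\|_\la .
\]
Since $\|q\|<1$, we have $|\nu|+\|w\|_{\cH}+\la g\ls1$.

\subsection{Equations of $\zeta$, $\nu$, and $w$}

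\begin{prop}[Modulation estimates]\label{prop:mod}
As long as a solution stays in $\cT$, the parameters $\zeta,\nu$ are $C^1$ in time, and $i\partial_tw-H_\la w=F$ for some $F\in C_t\cH$. They satisfy
\[
|\zeta_t-\nu|\ls\la g,\qquad|\nu_t|\ls|\nu|g+\la g^2,\qquad\|F\|_{\cH}\ls\la^{-1}|\nu|+g .
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} Exact equations.

Differentiate the orthogonality conditions in time, and use \eqref{eq:u} and the rescaled form of \eqref{eq:null}. For $Z=Z^j$ this gives
\begin{multline}\label{eq:zeta}
(\partial Q_\zeta[\zeta_t-\nu],Z_\zeta)_r-(\eps,\partial Z_\zeta[\zeta_t-\nu])_r\\
=(p,L_{Q_\zeta}iZ_\zeta)_r+(q,(L_u-L_{Q_\zeta})iZ_\zeta)_r+(\eps,\partial Z_\zeta[\nu])_r .
\end{multline}

Next, \eqref{eq:q} reads $i\partial_tq=A_\la^*A_\la q+Uq$, where
\begin{gather*}
U=\frac{(2h_\la+\beta)\beta}{r^2}-\Re(\overline{Q_\zeta}\eps)-\tfrac12|\eps|^2+V,\\
\beta=a[u]-a[Q_\zeta]=-\int_0^r\big(\Re(\overline{Q_\zeta}\eps)+\tfrac12|\eps|^2\big)r'dr' .
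\end{gather*}
Substituting $q=c\Phi_\la+A_\la^*w$, we find
\begin{equation}\label{eq:F}
F=J_\la f,\qquad i\|\Phi\|^2c_t=\langle f,\Phi_\la\rangle,\qquad f=Uq-i\la_t\big(c\,\partial_\la\Phi_\la+(\partial_\la A_\la^*)w\big).
\end{equation}

We now compute $\langle f,\Phi_\la\rangle$. First, $\langle\partial_\la\Phi_\la,\Phi_\la\rangle=0$ and
\[
\langle(U-V)\Phi_\la,\Phi_\la\rangle=\|A_u\Phi_\la\|^2=\|\beta\Phi_\la/r\|^2 .
\]
Second, \eqref{eq:alg} gives
\[
V=-\Im(\nu/\zeta)(h_\la+k)+V_1,\qquad V_1=\int_r^\infty\Re(\overline{Q_\zeta}p+\bar\eps q)\,dr',
\]
and $\langle(h+k)\Phi,\Phi\rangle=m\|\Phi\|^2$. Hence $\langle f,\Phi_\la\rangle=-m\Im(\nu/\zeta)c\|\Phi\|^2+\mathcal E$, with
\begin{equation}\label{eq:E}
\mathcal E=c\|\beta\Phi_\la/r\|^2+c\langle V_1\Phi_\la,\Phi_\la\rangle+\langle Up,\Phi_\la\rangle-i\la_t\langle(\partial_\la A_\la^*)w,\Phi_\la\rangle .
\end{equation}
Since $\theta_t=\Im(\zeta_t/\zeta)$, the leading terms cancel in the equation for $\nu$:
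\begin{equation}\label{eq:nu}
\nu_t=-im\nu\Im\frac{\zeta_t-\nu}{\zeta}-\frac{2e^{-im\theta}}{\|\Phi\|^2}\mathcal E .
\end{equation}

\textbf{Step 2.} Normalization.

Fix a time, and let $\mu$ be the value of $\la$ at that time. Apply the scaling and phase rotation that send $\zeta$ to $1$. For the transformed solution, $\|q\|\le\mu\ll1$. In terms of it, set
\[
n=\|w\|_1,\qquad e=n+\mu^2,\qquad N=|c|+e\ls\mu .
\]
In terms of the original solution, $e=\mu^2g$ and $2|c|=\mu|\nu|$. The sizes of $\zeta_t-\nu$, $\nu_t$, and $\|F\|_{\cH}$ are multiplied by $\mu$, $\mu^3$, and $\mu^3$ respectively. So it suffices to prove, after normalization, that
\begin{equation}\label{eq:normalized}
|\zeta_t-\nu|\ls e,\qquad|\nu_t|\ls Ne,\qquad\|F\|_{\cH}\ls N\mu .
\end{equation}

\textbf{Step 3.} Pointwise bounds.

By \eqref{eq:coer}, $\|\eps\|_{\cH}\ls\mu$ and $|\eps|\ls\min\{\mu,N(1+r)\}$. We also have $\|\eps\|\ls1$ and $Q\ls(1+r)^{-3}$. Therefore
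\begin{equation}\label{eq:beta}
|\beta|\ls\min\{1,\mu r\},\qquad\frac{|\beta|}{r^2}\ls\frac N{1+r}+\min\{\mu^2,\mu N(1+r)\}.
\end{equation}
The first bound uses $\int_0^r|\eps|^2r'dr'\le r\|\eps\|\|\eps/r\|$. By Cauchy--Schwarz,
\[
\int_r^\infty Q|q|\,dr'\ls\frac N{1+r},\qquad\int_0^r|\eps||q|\,dr'\ls\min\{\mu^2,\mu N(1+r)\},\qquad|V_1|\ls e .
\]
With the constant $U_0=\int_0^\infty\Re(\bar\eps q)dr=O(\mu^2)$, we conclude that
\begin{equation}\label{eq:U}
|U-U_0|\ls\frac N{1+r}+\min\{\mu^2,\mu N(1+r)\}.
\end{equation}
Finally,
\begin{equation}\label{eq:LL}
(L_u-L_Q)\phi=-\frac\beta r\phi+\eps B_u\phi+QB_\eps\phi .
\end{equation}
If $|\phi|\ls Q$, then $|B_u\phi|\ls1/r$ and $|B_\eps\phi|\ls\mu$. Hence \eqref{eq:LL} is $O(\mu)$ in $L^2$ for such $\phi$.

\textbf{Step 4.} Proof of \eqref{eq:normalized}.

The left side of \eqref{eq:zeta} is a uniformly invertible matrix applied to $\zeta_t-\nu$. Since $(1+r)L_Q(iZ)\in L^2$, the right side is $O(n+\mu^2)$. This proves the first bound, and shows that $|\zeta_t|\ls N$. The third bound follows from \eqref{eq:F}, \eqref{eq:U}, and \eqref{eq:dl}.

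For the second bound we estimate \eqref{eq:E}. Its first, second, and fourth terms are $O(N\mu^2)$, $O(Ne)$, and $O(Nn)$. In the third term we may replace $U$ by $U-U_0$, because $p\perp\Phi$. Splitting at $r=1/\mu$ gives
\[
|\langle Up,\Phi\rangle|\ls Nn+\mu Nn\|(1+r)^2\Phi\|_{L^2(r<1/\mu)}+\mu^3\|\Phi\|_{L^2(r>1/\mu)}\ls Nn+\mu^4 .
\]
Thus $|\mathcal E|\ls Ne$, and \eqref{eq:nu} completes the proof.
\end{proof}

\subsection{Difference estimates}
Formulas \eqref{eq:zeta}--\eqref{eq:nu} express $\zeta_t$, $\nu_t$, and $F$ as smooth functions of $u(t)\in\cT$. We may therefore differentiate them with respect to the initial datum. Let $\delta$ denote this derivative in a given direction, taken at fixed $(t,r)$. Set
\[
x=|\delta\zeta|+\la|\delta\nu|,\qquad X=x+\la\|A_\la^*\delta w\|,\qquad\tilde g=\|\delta w\|_\la .
\]

\begin{prop}[Difference estimates]\label{prop:diff}
As long as a solution stays in $\cT$, we have $i\partial_t\delta w-H_\la\delta w=\delta F+G$ with $G=\delta\la\,(\partial_\la H_\la)w$. Moreover,
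\begin{gather*}
|\delta\zeta_t-\delta\nu|+\la|\delta\nu_t|\ls gX+\la\tilde g,\\
\|\delta F\|_{\cH}\ls\la^{-2}x+\la^{-1}X+\tilde g,\qquad\|G\|_{\la,*}\ls\la^{-1}xg .
\end{gather*}
\end{prop}

\begin{proof}
The bound for $G$ follows from \eqref{eq:dl}. For the others, normalize as in Step 2 above, applying the same fixed symmetry to all nearby solutions. In the normalized variables put $d=|\delta\zeta|$ and $\tilde n=\|\delta w\|_1$; the latter equals $\mu^2\tilde g$. The quantities $x$ and $X$ become
\[
x=\mu d+|\delta\nu|,\qquad X=x+\|A_1^*\delta w\| .
\]
Let $X'=x+\tilde n\le X$. It suffices to show that
\begin{equation}\label{eq:dnorm}
|\delta\zeta_t-\delta\nu|\ls de+\tilde n+\mu X,\quad|\delta\nu_t|\ls eX+\mu\tilde n,\quad\|\delta F\|_{\cH}\ls\mu X'+\mu^2X .
\end{equation}

\textbf{Step 1.} The variations of $q$, $\eps$, and $U$.

We have $|\delta c|\ls x$, $|\delta Q_\zeta|\ls dQ$, and $|\delta\Phi_\la|\ls d\Phi$. By \eqref{eq:dl},
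\[
\|(1+r)^{-1}\delta p\|\ls\tilde n+dn,\qquad\|\delta p\|+\|\delta q\|\ls X,\qquad\|(1+r)^{-1}\delta q\|\ls X' .
\]
Since $\delta q=L_u\delta u$ and $L_Q\delta Q_\zeta=0$, the bound on \eqref{eq:LL} gives $\|L_u\delta\eps-\delta q\|\ls\mu d$. The orthogonality conditions give $|(\delta\eps,Z^j)_r|\ls\mu d$. By Lemma~\ref{lem:coer},
\[
\|\delta\eps\|_{\cH}\ls X,\qquad\|(1+r)^{-1}|\delta\eps|_{-1}\|\ls X' .
\]
In particular $|\delta\eps|\ls\min\{X,(1+r)X'\}$. Now
\[
\delta\beta=-\int_0^r\Re\big(\overline{\delta Q_\zeta}\,\eps+Q\,\delta\eps+\bar\eps\,\delta\eps\big)r'dr',\qquad|\delta h_\la|\ls d\,r^2Q^2 .
\]
The computations of Step 3 above therefore give
\begin{equation}\label{eq:dU}
|\delta\beta|\ls rX,\qquad\frac{|\delta\beta|}{r^2}+|\delta U|\ls\frac{X'}{1+r}+\mu X,\qquad|\delta V_1|\ls dn+\tilde n+\mu X .
\end{equation}
Differentiating the three terms in \eqref{eq:LL} also gives $\|\delta((L_u-L_{Q_\zeta})iZ^j_\zeta)\|\ls X$.

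\textbf{Step 2.} The equation for $\zeta$.

The matrix on the left of \eqref{eq:zeta} has variation $O(d+X)$, and it acts on a vector of size $O(e)$. The three terms on the right have variations $O(dn+\tilde n)$, $O(\mu X)$, and $O(\mu X)$. This proves the first bound in \eqref{eq:dnorm}. It also shows that $|\delta\la_t|\ls X'+\mu X$.

\textbf{Step 3.} The forcing term.

By \eqref{eq:U} and \eqref{eq:dU}, $\|\delta(Uq)\|\ls\mu X'+\mu^2X$. The other terms of $f$ obey the same bound, by Step 2, \eqref{eq:dl}, and $|\la_t|\ls\mu$. Finally, $\|(\delta J_\la)f\|_{\cH}\ls d\mu^2\le\mu x$. This proves the third bound.

\textbf{Step 4.} The equation for $\nu$.

The first term in \eqref{eq:nu} has variation $O(eX+\mu\tilde n)$ by Step 2. The variation of $e^{-im\theta}$ contributes $O(d\mu e)=O(eX)$. For the four terms of \eqref{eq:E} we have
\begin{align*}
|\delta(c\|\beta\Phi_\la/r\|^2)|&\ls\mu^2X,\\
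|\delta(c\langle V_1\Phi_\la,\Phi_\la\rangle)|&\ls xe+\mu(de+\tilde n+\mu X),\\
|\delta\langle Up,\Phi_\la\rangle|&\ls X'n+\mu(\tilde n+dn)+\mu^2X,\\
|\delta(\la_t\langle(\partial_\la A_\la^*)w,\Phi_\la\rangle)|&\ls Xn+\mu(\tilde n+dn).
\end{align*}
Each line is $O(eX+\mu\tilde n)$, since $\mu d\le X$ and $n+\mu^2=e$.
\end{proof}

\section{Pseudoconformal blow-up}\label{sec:rigid}

\subsection{Consequences of the modulation estimates}
Consider a solution in $\cT$. We call a time interval $I$ \emph{short} if
\[
\int_I(\la^{-1}|\nu|+g)\,dt\le\kappa .
\]
By Proposition~\ref{prop:mod}, $|\zeta_t|/\la\ls\la^{-1}|\nu|+g$. We fix $\kappa>0$ so small that $|\la(t)/\la(t')-1|\le\kappa_0$ on short intervals.

\begin{lem}\label{lem:short}
On a short interval $I=[t_1,t_2]$ of length $\tau$, we have $\int_Ig^2dt\ls1$ and
\[
|\nu(t)-\nu(t_1)|\ls\tau^{1/2}|\nu(t_1)|+\la(t_1),\qquad\int_I|\zeta_t-\nu|\,dt\ls\tau^{1/2}\la(t_1).
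\]
\end{lem}

\begin{proof}
We have $\tau\le\kappa$ and $\int_I\|F\|_{\cH}dt\ls1$. Hence Proposition~\ref{prop:LS} gives $\int_Ig^2dt\ls1$, and so $\int_Ig\,dt\ls\tau^{1/2}$. Now integrate Proposition~\ref{prop:mod}, using Gr\"onwall's inequality for $\nu$.
\end{proof}

\begin{lem}[Free motion]\label{lem:free}
Suppose that $u\in\cT$ and $\la\le\la^*$ on $[t_0,t^*]$. Let $\nu_0=\nu(t_0)$, and assume that $\vartheta=(\la^*/|\nu_0|)^{1/2}$ is sufficiently small. Then $t^*-t_0\ls\vartheta^2$, and on $[t_0,t^*]$,
\[
|\nu(t)-\nu_0|\ls\vartheta|\nu_0|,\qquad|\zeta(t)-\zeta(t_0)-\nu_0(t-t_0)|\ls\vartheta\la^* .
\]
\end{lem}

\begin{proof}
By continuity we may assume that $|\nu-\nu_0|\le|\nu_0|/10$, provided that we improve this bound. Partition $[t_0,t^*]$ into short intervals $I_j=[t_j,t_{j+1}]$, with equality in the definition for all but the last one. Let $\tau_j=|I_j|$ and $\la_j=\la(t_j)$. Then $\tau_j\ls\la_j/|\nu_0|\le\vartheta^2$, so $\int_{I_j}g\,dt\ls\vartheta\ll\kappa$. Except on the last interval, it follows that $\tau_j\sim\la_j/|\nu_0|$.

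Let $\xi_j=-\Re(\zeta(t_j)\bar\nu_0)/|\nu_0|$. Except on the last interval, Lemma~\ref{lem:short} gives
\begin{equation}\label{eq:xi}
\xi_j-\xi_{j+1}\ge\tfrac9{10}|\nu_0|\tau_j-C\vartheta\la_j\gtrsim\la_j .
\end{equation}
We have $|\xi|\ls\la_j$ for $\xi\in[\xi_{j+1},\xi_j]$. Thus for $s\in\{\frac12,1\}$,
\[
\sum_j\la_j^s\ls(\la^*)^s+\int_{-\la^*}^{\la^*}|\xi|^{s-1}d\xi\ls(\la^*)^s .
\]
Hence $t^*-t_0\ls\la^*/|\nu_0|$. By Lemma~\ref{lem:short} again,
\[
|\nu(t)-\nu_0|\ls\sum_j\big((|\nu_0|\la_j)^{1/2}+\la_j\big)\ls\vartheta|\nu_0|,\qquad\int_{t_0}^{t^*}|\zeta_t-\nu|\,dt\ls\vartheta\la^* .
\]
This improves the bootstrap assumption and proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Rescale so that $\|q\|<1$, and take $M_0>\|u\|$. For $t$ near $T$ we have $u(t)\in\cT$, and $\la(t)\to0$.

We first claim that $|\nu(t)|/\la(t)\to\infty$. Suppose that $|\nu(t_1)|\le K\la(t_1)$. On a short interval $[t_1,t_2]$ of length $\tau$, Lemma~\ref{lem:short} gives $|\nu|\ls(K+1)\la$. Hence
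\[
\int_{t_1}^{t_2}(\la^{-1}|\nu|+g)\,dt\ls(K+1)\tau+\tau^{1/2}.
\]
If $T-t_1$ is small depending on $K$, this integral is less than $\kappa/2$. By continuity, $[t_1,t_2]$ is then short for every $t_2<T$. This contradicts $\la\to0$ and proves the claim.

Let $\la^*(t)=\sup_{[t,T)}\la$. There are times $t_0$ arbitrarily close to $T$ with $\la(t_0)=\la^*(t_0)$. By the claim, Lemma~\ref{lem:free} applies from such a time, and it gives $|\nu|\sim|\nu(t_0)|>0$ on $[t_0,T)$. Applying the lemma again from each $t\ge t_0$, we see that $\nu$ has a limit $\nu^*\ne0$, and that $|\zeta(t)-\nu^*(t-T)|\ls\la^*(t)^{3/2}$. It follows that $\la^*(t)\ls T-t$. Therefore
\begin{equation}\label{eq:rate}
\zeta(t)=\nu^*(t-T)+O((T-t)^{3/2}),\qquad\nu(t)\to\nu^*\ne0 .
\end{equation}
With $\ell=|\nu^*|$ and $\gamma^*=k\arg(-\nu^*)$, we get $\|Q_{\zeta(t)}-Q_{\ell(T-t),\gamma^*}\|\to0$.

It remains to show that $\eps(t)$ converges in $L^2$; the argument is of the type used in \cite{MR,KKO22}. By \eqref{eq:coer}, $\eps(t)$ is bounded in $H^1_m$. For $\phi\in C_c^\infty(0,\infty)$, \eqref{eq:u} gives $|\partial_t(u,\phi)_r|\le\|q\|\|L_u(i\phi)\|\ls_\phi1$. Also $Q_{\zeta(t)}\rightharpoonup0$ in $L^2$. So $\eps(t)$ converges weakly in $H^1_m$ to some $u^*$, and hence strongly in $L^2_{\rm loc}$. By \eqref{eq:flux},
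\begin{equation}\label{eq:tight}
\Big|\frac d{dt}\int(1-\chi_R)|u|^2r\,dr\Big|\ls R^{-1}\|u\|\|q\| .
\end{equation}
Thus no charge escapes to infinity, and $\eps(t)\to u^*$ in $L^2$. \qed

\section{$C^1$ blow-up manifold}\label{sec:manifold}

\subsection{The complex collision time}
Fix $\ell_0>0$; constants may now depend on $M_0$ and $\ell_0$. For a sufficiently small $\la_*>0$, consider the open set of contracting solitons
\[
\cO=\{u\in\cT:\ |\nu|>\ell_0,\ \la<\la_*,\ |\arg(-\zeta/\nu)|<\pi/8\}.
\]
For $u_0\in\cO$, let $[0,T_e)$ be the maximal interval on which the solution exists and $\la<4\la_*$. Since $\la\sim\|u\|_{\cH}^{-1}$, the solution stays in $\cT$ on this interval. Lemma~\ref{lem:free} gives $T_e\ls\la_*$ and $\nu(t)=\nu(0)+O(\la_*^{1/2})$.

\begin{lem}[Collision time]\label{lem:time}
To each $u_0\in\cO$ one can assign $\nu_c\in\C$ and $\ft=t_c+i\eta\in\C$ such that, on $[0,T_e)$,
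\begin{equation}\label{eq:line}
\zeta(t)=\nu_c(t-\ft)\big(1+O(|t-\ft|^{1/2})\big),\qquad|\nu(t)-\nu_c|\ls|t-\ft|^{1/2}.
\end{equation}
If $\eta=0$, then $t_c=T_e=T_+$. If $\eta\ne0$, then $T_+>T_e\ge t_c+c_0\la_*$ for a constant $c_0>0$. The sets $\cO_\pm=\{u_0\in\cO:\pm\eta>0\}$ are open.
\end{lem}

\begin{proof}
Initially $\Re(\zeta/\nu)<0$. If $T_e<T_+$, then $\la(T_e)=4\la_*$ and $\zeta(T_e)=\zeta(0)+\nu(0)T_e+O(\la_*^{3/2})$. As $|\zeta(0)|<\la_*$, this forces $\Re(\zeta/\nu)>0$ at $T_e$.

If $\Re(\zeta/\nu)$ vanishes in $[0,T_e)$, let $t_c$ be its first zero. Set $\nu_c=\nu(t_c)$ and $\ft=t_c-\zeta(t_c)/\nu_c$, so that $\eta\ne0$. Otherwise $T_e=T_+$. In that case set $\ft=t_c=T_+$ and $\nu_c=\lim_{t\uparrow T_+}\nu(t)$.

Let $I$ be the interval between $t$ and $t_c$, and let $\la^*=\sup_I\la$. For $t'\in I$, Lemma~\ref{lem:free} gives
\[
|\nu(t')-\nu_c|\ls(\la^*)^{1/2},\qquad|\zeta(t')-\nu_c(t'-\ft)|\ls(\la^*)^{3/2}.
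\]
Since $|t'-\ft|\le|t-\ft|$ on $I$, we get $\la^*\ls|t-\ft|$. This proves \eqref{eq:line}. If $\eta\ne0$, then $\la\gtrsim|\eta|$, so $T_e<T_+$. Comparing \eqref{eq:line} at $t=0$ and at $t=T_e$ then gives $T_e-t_c\gtrsim\la_*$.

Finally, let $u_0\in\cO_\pm$, and choose $t'<T_e$ with $\Re(\zeta/\nu)(t')>0$. Nearby data have the same property, so they have $\eta\ne0$ and $t_c<t'$. By \eqref{eq:line}, the increment of $\arg\zeta$ over $[0,t']$ is
\[
\arctan\frac{t'-t_c}\eta+\arctan\frac{t_c}\eta+O(\la_*^{1/2}).
\]
The angle condition in the definition of $\cO$ gives $t_c>|\eta|$. So this increment has the sign of $\eta$ and modulus at least $\pi/5$. It depends continuously on the datum, and hence the sign of $\eta$ is locally constant.
\end{proof}

We write $\cO_0=\{u_0\in\cO:\eta=0\}$, which is closed in $\cO$.

\subsection{Reduction of Theorem \ref{thm:main}}

\begin{prop}[Differentiability of the collision time]\label{prop:C1}
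For $\bar u\in\cO_0$ there is a bounded real-linear map $\fl_{\bar u}:H^1_m\to\C$, depending continuously on $\bar u$ in operator norm, such that
\begin{equation}\label{eq:strict}
\ft(u_0)-\ft(u_*)=\fl_{\bar u}(u_0-u_*)+o(\|u_0-u_*\|_{H^1_m})
\end{equation}
as $u_0\to\bar u$ in $\cO$ and $u_*\to\bar u$ in $\cO_0$. In terms of the parameters of $\bar u$,
\begin{equation}\label{eq:trans}
\Im\fl_{\bar u}(v)=-\frac{4k}{|\nu_c|^2\|\Phi\|^2}(v,Q_{\zeta(0)})_r+O\big(\la(0)^{3/2}\|v\|_{\cH}\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:C1}]
We start with an observation. Consider a $C^1$ curve in $\cO$ whose velocity $v$ satisfies $\Im\fl(v)>0$ wherever the curve meets $\cO_0$. By \eqref{eq:strict}, each intersection is isolated, and there the curve passes from $\cO_-$ to $\cO_+$. Between two consecutive intersections the curve would lie in $\cO_+\cup\cO_-$ and meet both sets. This is impossible, since the sets are open and disjoint. Hence such a curve meets $\cO_0$ at most once.

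Let $\bar u\in\cO_0$ and $v_0=-Q_{\zeta(0)}$. Since $\|v_0\|_{\cH}\sim\la(0)^{-1}$, \eqref{eq:trans} gives $\Im\fl_{\bar u}(v_0)\sim1$. Write nearby data as $\bar u+z+\sigma v_0$ with $z\in\ker\Im\fl_{\bar u}$. For small $\sigma_0>0$ we have $\bar u\pm\sigma_0v_0\in\cO_\pm$. By openness, $\bar u+z\pm\sigma_0v_0\in\cO_\pm$ for all $z$ in a small ball. By connectedness and the observation, for each such $z$ there is exactly one $\sigma=\Sigma(z)\in(-\sigma_0,\sigma_0)$ giving a point of $\cO_0$. The points above it lie in $\cO_+$, and those below it lie in $\cO_-$.

The function $\Sigma$ is continuous because $\cO_\pm$ are open. Now take the imaginary part of \eqref{eq:strict} at a point $u_*$ of the graph, for pairs of points on the graph. This shows that $\Sigma$ is differentiable there, with differential $z\mapsto-\Im\fl_{u_*}(z)/\Im\fl_{u_*}(v_0)$. Hence $\Sigma$ is $C^1$. The real part of \eqref{eq:strict} shows that $T_+$ is $C^1$ on the graph. After shrinking the neighborhood, \eqref{eq:strict} at $\bar u$ also gives
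\[
\operatorname{sgn}\eta=\operatorname{sgn}(\sigma-\Sigma(z)),\qquad|\eta|\sim|\sigma-\Sigma(z)| .
\]
The last quantity is comparable to the distance to the graph. Moreover, $\ft$ is continuous at every point of $\cO_0$.

Now let $\bar u_0$ be as in the theorem, rescaled so that $\|q\|<1$. Take $M_0>\|\bar u_0\|$ and $\ell_0=|\nu^*|/2$. By \eqref{eq:rate}, the value $\bar u$ of this solution at a time $T_0$ close to $\bar T$ belongs to $\cO_0$. The flow from time $0$ to time $T_0$ is a local diffeomorphism. Let $\mathcal U$ be the preimage of the neighborhood of $\bar u$ constructed above, and let $T_1=\bar T+c_0\la_*/2$. We measure $t_c$ and $T_e$ in the original time variable.

If the neighborhood is small, then $t_c$ is close to $\bar T$. By Lemma~\ref{lem:time}, data on the graph blow up before $T_1$, while data off the graph have $T_e>T_1$. Finally, \eqref{eq:rot} follows by taking the modulus and the argument in \eqref{eq:line}, with $\ell=|\nu_c|$ and $\gamma=k\theta$. The remainder is bounded by \eqref{eq:coer}.
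\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
The set $\{(u_0,T_+(u_0)):T_+(u_0)<\infty\}\subset H^1_m\times\R$ is a separable metric space. It is covered by its intersections with the open sets $\mathcal U\times(0,T_1)$ from Theorem~\ref{thm:main}, and hence by countably many of them. Each intersection projects onto a hypersurface $\cM$. Backward blow-up is handled by time reversal.
\end{proof}

\subsection{Estimates for the linearized flow}

\begin{lem}\label{lem:linflow}
Let $u_0\in\cO$ and $t^*<T_e$. Suppose that
\begin{equation}\label{eq:cone}
|\arg(-\zeta(t)/\nu(0))|\le\pi/4\quad\text{on }[0,t^*].
\end{equation}
Let $\delta$ be the derivative in the direction $v\in H^1_m$. Then $X(0)\ls\la(0)\|v\|_{\cH}$, and for $0\le t\le t'\le t^*$,
\begin{equation}\label{eq:lin1}
|\delta\zeta(t')-\delta\zeta(t)-(t'-t)\delta\nu(0)|\ls\la(t)^{1/2}X(0).
\end{equation}
In particular,
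\begin{equation}\label{eq:lin2}
|\delta\zeta(t)|\ls\|v\|_{\cH},\qquad|\delta\zeta(t')-\delta\zeta(t)|\ls\la(t)^{1/2}\|v\|_{\cH}.
\end{equation}
\end{lem}

\begin{proof}
Normalize so that $\zeta(0)=1$. The orthogonality conditions give $|\delta\zeta(0)|\ls\|v\|_{\cH}$, and $\|\delta q(0)\|=\|L_{u_0}v\|\ls\|v\|_{\cH}$. Undoing the normalization, we get
\begin{equation}\label{eq:init}
X(0)\ls\la(0)\|v\|_{\cH},\qquad|\delta\zeta(0)|\ls\la(0)^2\|v\|_{\cH}.
\end{equation}

Partition $[0,t^*]$ as in Lemma~\ref{lem:free}. Then $\tau_j\ls\la_j$, and $\xi_j\sim\la_j$ by \eqref{eq:cone}. Thus \eqref{eq:xi} implies geometric decay:
\begin{equation}\label{eq:geo}
\la_j\ls2^{-c_1(j-i)}\la_i\qquad(i\le j)
\end{equation}
for a constant $c_1>0$. In particular $t^*-t\ls\la(t)$. Let $x_j$, $X_j$, $W_j$ be the values of $x$, $X$, $\|A_\la^*\delta w\|$ at $t_j$. Set
\[
X_j^*=\sup_{I_j}X+\la_j\|\tilde g\|_{L^2(I_j)} .
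\]

\textbf{Step 1.} Estimates on one interval.

By Proposition~\ref{prop:diff} and $\|g\|_{L^2(I_j)}\ls1$,
\begin{equation}\label{eq:one}
\int_{I_j}\big(|\delta\zeta_t-\delta\nu|+\la|\delta\nu_t|\big)dt\ls\la_j^{1/2}X_j^* .
\end{equation}
Hence $\sup_{I_j}x\ls x_j+\la_j^{1/2}X_j^*$. Using Proposition~\ref{prop:diff} again,
\begin{equation}\label{eq:src}
\la_j\int_{I_j}\|\delta F\|_{\cH}\,dt+\la_j\big\|\|G\|_{\la,*}\big\|_{L^2(I_j)}\ls x_j+\la_j^{1/2}X_j^* .
\end{equation}
Proposition~\ref{prop:LS} now gives $X_j^*\ls X_j+\la_j^{1/2}X_j^*$. Therefore $X_j^*\ls X_j$.

\textbf{Step 2.} Energy estimate.

Iterating the last bound would lose a constant factor on each interval, so we use the energy identity. By \eqref{eq:dl} and $|\la_t|\ls1$,
\[
\Big|\frac d{dt}\|A_\la^*\delta w\|^2\Big|\ls\|\delta F\|_{\cH}\|A_\la^*\delta w\|+\|G\|_{\la,*}\,\tilde g+\la\tilde g^2 .
\]
With \eqref{eq:src}, this gives $\la_j^2(W_{j+1}^2-W_j^2)\le C(x_j+\la_j^{1/2}X_j)X_j$. Since $X_j=x_j+\la_jW_j$, we obtain
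\[
W_{j+1}\le(1+C\la_j^{1/2})W_j+Cx_j/\la_j .
\]
By \eqref{eq:geo}, the product of the factors $1+C\la_j^{1/2}$ is bounded, and
\begin{equation}\label{eq:W}
\la_jW_j\ls\la_jW_0+\sum_{i<j}\frac{\la_j}{\la_i}x_i\ls X_0+\max_{i<j}x_i .
\end{equation}

\textbf{Step 3.} Closing the estimates.

Let $\bar X=\max_jX_j$. Summing \eqref{eq:one} with the help of \eqref{eq:geo} gives
\begin{gather*}
|\delta\nu(t)-\delta\nu(0)|\ls\la(t)^{-1/2}\bar X,\\
|\delta\zeta(t')-\delta\zeta(t)-(t'-t)\delta\nu(0)|\ls\la(t)^{1/2}\bar X .
\end{gather*}
Thus $x_j\ls X_0+\la(0)^{1/2}\bar X$ for all $j$. By \eqref{eq:W} the same bound holds for $\bar X$, so $\bar X\ls X_0$. This proves \eqref{eq:lin1}. Finally, \eqref{eq:lin2} follows from \eqref{eq:lin1}, \eqref{eq:init}, and $t'-t\ls\la(t)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:C1}}
Fix a branch of $\zeta$ near $\bar u$. Write $\zeta(t;u_0)$ to show the dependence on the datum, and $D\zeta(t;u_0)$ for the differential with respect to $u_0$.

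\textbf{Step 1.} Definition of $\fl$.

For $u_*\in\cO_0$, \eqref{eq:line} shows that \eqref{eq:cone} holds up to the blow-up time. By \eqref{eq:lin2}, $D\zeta(t;u_*)$ converges in operator norm as $t\uparrow T_+(u_*)$. Its limit $\mathcal D(u_*)$ satisfies
\[
\|\mathcal D(u_*)-D\zeta(t;u_*)\|_{\rm op}\ls\la(t;u_*)^{1/2}.
\]
Likewise $|\nu_c(u_0)-\nu(t;u_0)|\ls\la(t;u_0)^{1/2}$ for every $u_0\in\cO$, by \eqref{eq:line}. For fixed $t<T_+(\bar u)$, the quantities $D\zeta(t;\cdot)$, $\nu(t;\cdot)$, and $\la(t;\cdot)$ are continuous at $\bar u$. Moreover $\la(t;\bar u)\to0$ as $t\uparrow T_+(\bar u)$. It follows that $\mathcal D$ is continuous on $\cO_0$, and that $\nu_c(u_0)\to\nu_c(\bar u)$ as $u_0\to\bar u$. We set
\[
\fl_{u_*}=-\mathcal D(u_*)/\nu_c(u_*).
\]

\textbf{Step 2.} Proof of \eqref{eq:strict}.

Let $\varrho=\|u_0-u_*\|_{H^1_m}$ and $u_\sigma=u_*+\sigma(u_0-u_*)$ for $\sigma\in[0,1]$. Let $t_\varrho=T_+(u_*)-K\varrho$, where $K$ is a large constant. We claim that all $u_\sigma$ satisfy the hypotheses of Lemma~\ref{lem:linflow} on $[0,t_\varrho]$.

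Indeed, suppose that they all do so up to a time $t\le t_\varrho$. Then \eqref{eq:lin2} and $\la(t;u_*)\gtrsim K\varrho$ give
\[
|\zeta(t;u_\sigma)-\zeta(t;u_*)|\le C\varrho\le\tfrac1{10}\la(t;u_*).
\]
Hence $\la(t;u_\sigma)$ is bounded below and is less than $2\la_*$. Also $\nu(0;u_\sigma)$ is close to $\nu(0;u_*)$, so \eqref{eq:cone} holds with room to spare. The claim follows by continuity.

For fixed $t<T_+(\bar u)$, we have $t<t_\varrho$ once $u_0,u_*$ are close enough to $\bar u$. By \eqref{eq:lin2},
\[
\|D\zeta(t_\varrho;u_\sigma)-D\zeta(t;u_\sigma)\|_{\rm op}\ls\la(t;u_\sigma)^{1/2}.
\]
Let first $u_0,u_*\to\bar u$, and then $t\uparrow T_+(\bar u)$. This shows that $D\zeta(t_\varrho;u_\sigma)\to\mathcal D(\bar u)$, uniformly in $\sigma$. Integrating in $\sigma$, we get
\[
\zeta(t_\varrho;u_0)-\zeta(t_\varrho;u_*)=\mathcal D(\bar u)(u_0-u_*)+o(\varrho).
\]
Both terms on the left are $O(\varrho)$. By \eqref{eq:line} and Step 1, they equal $\nu_c(\bar u)(t_\varrho-\ft(u_0))+o(\varrho)$ and $\nu_c(\bar u)(t_\varrho-\ft(u_*))+o(\varrho)$ respectively. This proves \eqref{eq:strict}.

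\textbf{Step 3.} Proof of \eqref{eq:trans}.

Write $\zeta(0)=\mu e^{i\theta}$ and $v=(v^\flat)_{\zeta(0)}$, so that $\|v^\flat\|_{\cH}=\mu\|v\|_{\cH}$. By \eqref{eq:lin1} and \eqref{eq:init},
\[
\mathcal D(\bar u)v=t_c\,\delta\nu(0)+O(\mu^{1/2}\|v^\flat\|_{\cH}).
\]
In the normalized variables we have
\[
|\beta|\ls(\mu r)^{1/2},\quad\|r^{-1/2}\eps\|\ls\mu^{1/2},\quad|B_uv^\flat|\ls\|v^\flat\|_{\cH},\quad|B_\eps v^\flat|\ls\mu r\|v^\flat\|_{\cH}.
\]
Thus \eqref{eq:LL} gives $\|r^{-1/2}(L_u-L_Q)v^\flat\|\ls\mu^{1/2}\|v^\flat\|_{\cH}$. Since $r^{1/2}\Phi\in L^2$ and $c=\langle q,\Phi_\la\rangle/\|\Phi\|^2$, we obtain
\[
\mu e^{-i\theta}\delta\nu(0)=-2i\|\Phi\|^{-2}\langle L_Qv^\flat,\Phi\rangle+O(\mu^{1/2}\|v^\flat\|_{\cH}).
\]
By \eqref{eq:line} at $t=0$, we have $t_c=\mu|\nu_c|^{-1}(1+O(\mu^{1/2}))$ and $\nu_c=-|\nu_c|e^{i\theta}(1+O(\mu^{1/2}))$. Hence
\[
\fl_{\bar u}(v)=-\frac{2i\langle L_Qv^\flat,\Phi\rangle}{|\nu_c|^2\|\Phi\|^2}+O(\mu^{1/2}\|v^\flat\|_{\cH}).
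\]
Take imaginary parts and use $L_Q^*\Phi=2kQ$. \qed

\subsection{Proof of Theorem \ref{thm:near}}
We use two known results.
\begin{itemize}
\item[(a)] (\cite[Section~2]{LS}) The equation is well posed in $L^2$ by a contraction argument in Strichartz spaces. If a solution has finite $L^4_{t,x}$ norm on an interval, then so do the solutions with nearby $L^2$ data, and they are close to it in $L^\infty_tL^2$. A finite $L^4_{t,x}$ norm on $[t_1,\infty)$ implies forward scattering.
\item[(b)] (\cite{LL}) An $H^1_m$ solution with $\|u\|=\|Q\|$ whose $L^4_{t,x}$ norm blows up in finite time equals $S$, up to scaling, phase rotation, time translation, and time reversal.
\end{itemize}

\textbf{Step 1.} Reduction to $\cO$.

Let $u_0=Q+\eps_0\in\mathcal S_b$. Then $\|\eps_0\|_{\cH}\ls b$ and $|(\eps_0,Q)_r|\le\|\eps_0/r\|\|\Phi\|\ls b$. Hence $\|\eps_0\|^2\ls\alpha$. We expand
\[
q=L_Q\eps_0+\eps_0B_Q\eps_0+\tfrac12(Q+\eps_0)B_{\eps_0}\eps_0 .
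\]
The nonlinear terms are $O(b^2+\|\eps_0\|^2b)$ in $L^2$, and $L_Q(ir^2Q)=2i\Phi$. Thus $\|q+\frac{ib}2\Phi\|\ls\alpha b$. It follows that $\zeta=1+O(b)$ and $\nu=-b(1+O(\alpha))$.

After rescaling by the factor $b\|\Phi\|$, the datum belongs to $\cO$, with $M_0=2\|Q\|$, $\ell_0=1/(2\|\Phi\|)$, and $\la(0)\sim b$. Hence $|\ft|\ls b$. If $\eta\ne0$, then \eqref{eq:line} holds on $[0,t_1]$, where $t_1=c_0\la_*$ depends only on $m$. This gives \eqref{eq:rot}.

\textbf{Step 2.} Scattering when $\eta\ne0$.

Suppose that this fails for arbitrarily small $\alpha$. We obtain rescaled solutions $u_n$ with $\eta_n\ne0$ and $\alpha_n\to0$, which do not scatter. They satisfy $\|u_n\|\to\|Q\|$ and $\|u_n(0)\|_{L^2(r>R)}\to0$ for every $R>0$.

By \eqref{eq:line}, $\la_n(t_1)\sim t_1$, so $u_n(t_1)$ is bounded in $H^1_m$. By \eqref{eq:tight}, it is also tight in $L^2$. A subsequence therefore converges in $L^2$ to some $u_\infty\in H^1_m$ with $\|u_\infty\|=\|Q\|$.

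Consider the solution equal to $u_\infty$ at time $t_1$. It cannot have finite $L^4_{t,x}$ norm on $[0,t_1]$. Otherwise $u_n(0)$ would converge in $L^2$ by (a), whereas it concentrates at the origin. By (b), this solution is a time-reversed copy of $S$. In particular it has finite $L^4_{t,x}$ norm on $[t_1,\infty)$. By (a), $u_n$ is global in $L^2$ and scatters for large $n$, which is a contradiction.

A solution that is global in $L^2$ is global in $H^1_m$, since by Theorem~\ref{thm:rigid} a blow-up solution has no $L^2$ limit at the blow-up time.

\textbf{Step 3.} Conclusion.

By Step 2, $\cM_b$ is the set of data in $\mathcal S_b$ whose rescaling lies in $\cO_0$. It is a closed $C^1$ hypersurface by the proof of Theorem~\ref{thm:main}. Before rescaling we have $(v,Q_\zeta)_r=(v,Q)_r+O(b\|v\|_{\cH})$. So \eqref{eq:trans} shows that $\Im\fl$, evaluated on the rescaling of $v$, is a positive multiple of
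\[
-(v,Q)_r+O(b^{1/2}\|v\|_{\cH}).
\]
This is positive for the curves in the statement. The observation at the start of the proof of Theorem~\ref{thm:main} gives the uniqueness. \qed

\appendix
\section{Hardy inequalities and coercivity}\label{app}

The two lemmas below are variants of the variational argument and the nonlinear coercivity of Kim, Kwon, and Oh \cite{KKO22}. We include proofs because we need a weighted form that also applies to the linearized operator. We use the identity
\begin{equation}\label{eq:hardy}
\int_0^R\Big(|\partial_rf|^2+\frac{m^2}{r^2}|f|^2\Big)r\,dr=\int_0^R\Big|\partial_rf-\frac mrf\Big|^2r\,dr+m|f(R)|^2,\qquad f\in\cH .
\end{equation}

\begin{lem}[Compactness]\label{lem:comp}
If $\|u_n\|\le M_0$, $\|u_n\|_{\cH}=1$, and $\|D_{u_n}u_n\|\to0$, then a subsequence converges in $\cH$ to some $Q_\zeta$.
\end{lem}

\begin{proof}
Along a subsequence, $u_n\to u$ weakly in $H^1_m$ and locally uniformly on $(0,\infty)$. The $u_n$ are uniformly bounded. Hence $a[u_n]\to a[u]$ locally uniformly, and $D_uu=0$.

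Since $|a[u_n]-m|\ls r^2$, dominated convergence gives $(\partial_r-m/r)(u_n-u)\to0$ in $L^2(r<1)$. By \eqref{eq:hardy}, $(u_n-u)/r\to0$ in $L^2(r<1)$. The same holds on $r>1$, by local convergence and the $L^2$ bound. The relation $\partial_ru_n=D_{u_n}u_n+a[u_n]u_n/r$ then gives $u_n\to u$ in $\cH$. So $u$ is a nonzero function of zero energy, that is, $u=Q_\zeta$.
\end{proof}

\begin{lem}[Weighted coercivity]\label{lem:coer}
Let $u=Q+\eps$, with $\|u\|\le M_0$ and $\|\eps\|_{\cH}$ sufficiently small. Let $u_1,u_2\in\{Q+s\eps:0\le s\le1\}$ and $\mathcal K=D_u+u_1B_{u_2}$. Then for $\sigma\in\{0,1\}$ and $f\in\cH$,
\[
\|(1+r)^{-\sigma}|f|_{-1}\|\ls_{M_0}\|(1+r)^{-\sigma}\mathcal Kf\|+|(f,Z^1)_r|+|(f,Z^2)_r| .
\]
\end{lem}

\begin{proof}
Denote the right side by $Y$. Fix $R_0\ge1$ such that the $Z^j$ are supported in $(0,R_0)$ and $a[Q](R_0)\le-2$. Since $\eps$ is small in $L^\infty$ and $a[u]$ is decreasing, we have $a[u]\le-1$ on $[R_0,\infty)$.

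On $(0,R_0)$, \eqref{eq:hardy} gives
\[
\||f|_{-1}\|_{L^2(r<R_0)}\ls\|L_Qf\|_{L^2(r<R_0)}+\|f\|_{L^2(r<R_0)}+|f(R_0)| .
\]
The last two terms are compact. If $L_Qf=0$ on $(0,R_0)$, then $r^{-m}f$ solves a linear Volterra equation and is determined by its complex limit at $r=0$. So the kernel is $\operatorname{span}_\R\{hQ,iQ\}$, on which the functionals $(\cdot,Z^j)_r$ are independent. By the usual compactness argument, the last two terms may be replaced by $\sum_j|(f,Z^j)_r|$. Since $\mathcal K-L_Q$ is small on $(0,R_0)$, we conclude that
\[
\||f|_{-1}\|_{L^2(r<R_0)}+|f(R_0)|\ls Y .
\]

For $r\ge R_0$ we use
\[
\partial_r(r^{-2\sigma}|f|^2)=2(a[u]-\sigma)r^{-2\sigma-1}|f|^2+2r^{-2\sigma}\Re(\bar fD_uf).
\]
Let $\mathcal N(R)=\|(1+r)^{-\sigma}f/r\|_{L^2(r<R)}^2$. Integrating and using $a[u]\le-1$, we get
\[
\mathcal N(R)\ls Y^2+\|(1+r)^{-\sigma}u_1B_{u_2}f\|_{L^2(R_0<r<R)}^2 .
\]
By Cauchy--Schwarz, $|B_{u_2}f|(r)\le\|u_2\|(1+r)^\sigma\mathcal N(r)^{1/2}$. Therefore
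\[
\mathcal N(R)\ls Y^2+\|u_2\|^2\int_{R_0}^R|u_1|^2\mathcal N(r)\,r\,dr .
\]
Gr\"onwall's inequality gives $\mathcal N(\infty)\ls_{M_0}Y^2$. The bound for $\partial_rf$ follows from $\partial_rf=\mathcal Kf+a[u]f/r-u_1B_{u_2}f$.
\end{proof}

\end{document}
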